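\documentclass[11pt,a4paper]{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[DIV=12]{typearea}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fin}{f^{\mathrm{in}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ub}{\overline{b}}
\newcommand{\lb}{\underline{b}}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
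\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The scaling hypothesis for the Boltzmann equation\\ of ballistic annihilation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the scaling hypothesis for the homogeneous Boltzmann equation of hard spheres which annihilate at every collision, for symmetric data in every dimension. The isotropic self-similar profiles form a one-parameter family, and an isotropic solution approaches one of them if and only if its initial distribution varies regularly at zero velocity. Isotropy is not needed for regular data: all bounded even densities with finite mean speed which are continuous and positive at the origin lead to the same isotropic profile and the same anomalous decay exponent. No smallness condition is imposed.
\end{abstract}

\section{Introduction}

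\subsection{Ballistic annihilation and the scaling hypothesis}

This article concerns the large-time behaviour of the equation
\begin{equation}\label{eq:BA}
 \partial_t f(t,v)=-f(t,v)\int_{\R^d}|v-w|\,f(t,w)\dd w,\qquad v\in\R^d,\quad d\geq1.
\end{equation}
Here $f$ is the velocity distribution of a dilute gas of hard spheres which move freely and disappear in pairs when they touch. The right-hand side is the loss part of Boltzmann's collision operator. The model is a basic example of a reaction limited by ballistic motion \cite{BRL93,PTD02}, and its derivation from a particle system is studied in \cite{MaT10}.

Fast particles are removed first, so that the gas slows down while it is depleted. Ben-Naim, Redner and Leyvraz \cite{BRL93} predicted that an isotropic solution becomes self-similar, and that its density $n$ and mean speed $u$ behave like
\begin{equation}\label{eq:hyp}
 n(t)\sim t^{-\xi},\qquad u(t)\sim t^{-(1-\xi)}.
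\end{equation}
The exponent should depend only on $d$ and on the power $\mu$ in $f(0,v)\sim|v|^\mu$ as $v\to0$. We refer to this prediction as the \emph{scaling hypothesis}. Neither mass nor energy is conserved, so $\xi$ cannot be found by dimensional analysis. It is determined by a nonlinear eigenvalue problem.

That problem has been studied by formal and numerical methods in \cite{KrS01,Tri02,PTD02}. For $\mu=0$, Krapivsky and Sire \cite{KrS01} obtained $\xi\approx0.7695$ in one dimension and $1-\xi\sim(1-2^{-1/2})/d$ in high dimension. They also solved the variants of \eqref{eq:BA} in which $|v-w|$ is replaced by $1$ or $|v-w|^2$.

The rigorous theory of self-similarity has been developed for the related equation
\begin{equation}\label{eq:PBA}
 \partial_t f=(1-\alpha)Q(f,f)-\alpha f\int_{\R^d}|v-w|f(t,w)\dd w,
\end{equation}
where $Q$ is the elastic collision operator and $\alpha$ is the probability that a collision is reactive. Bagland and Lods proved that a self-similar profile exists if $\alpha$ lies below an explicit threshold \cite{BaL13}, and that it is unique for small $\alpha$ \cite{BaL15}. Alonso, Bagland and Lods \cite{ABL20} proved convergence to this profile for small $\alpha$. The last two results perturb the relaxation to a Maxwellian at $\alpha=0$. Equation \eqref{eq:BA} is the opposite case $\alpha=1$, where no term redistributes velocities. To our knowledge, the scaling hypothesis for it has not been proved before.

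The form of our estimate for isotropic solutions is suggested by the scheme by which Kuehn and Throm \cite{KuT19}, extending work of Fournier and Mischler \cite{FoM04}, treat the coagulation equation with forcing. That scheme combines uniform moment bounds with a functional inequality for the distance between two solutions, in which a linear removal term outweighs the nonlinearity. In \cite{KuT19,FoM04} the distance is a weighted $\ell^1$-norm, and a smallness condition is required. For \eqref{eq:BA} a linear removal term is created by the passage to self-similar variables, but there is no small parameter. We measure distances by dilations. With this choice the nonlinearity does not reduce the rate of contraction at all. A second contraction estimate, of probabilistic nature, shows that anisotropy disappears, although no particle ever changes its direction.

\subsection{Assumptions on the initial data and main results}

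We write $K(v)=|v|$ and $B_r=\{|v|\leq r\}$. A measure is \emph{even} if it is invariant under $v\mapsto-v$, and \emph{isotropic} if it is invariant under all orthogonal maps. We always assume that
\begin{equation}\label{eq:A0}
 \fin\text{ is an even probability measure on $\R^d$ with finite first moment.}
\end{equation}
Other values of the mass and other centres of symmetry are reached by rescaling time and translating $v$. We set $\m(r)=\fin(B_r)$ and consider two classes of data. The first is given by
\begin{equation}\label{eq:A1}
 \fin\text{ is isotropic,}\quad \m>0\text{ on }(0,\infty),\quad
 \lim_{r\to0}\frac{\m(\lambda r)}{\m(r)}=\lambda^\nu\text{ for all }\lambda>0,
\end{equation}
with some $\nu\in(0,\infty)$. A density which behaves like $|v|^\mu$ at zero has $\nu=d+\mu$. The second class is given by
\begin{equation}\label{eq:A2}
 \fin\text{ has a bounded density which is continuous and positive at }v=0.
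\end{equation}
In this case we put $\nu=d$.

\begin{definition}
A solution to \eqref{eq:BA} with initial condition $\fin$ is a measurable family $(f_t)_{t\geq0}$ of non-negative measures such that
\[
 f_t=\exp\Bigl(-\int_0^tK*f_{t'}\dd t'\Bigr)\fin\qquad\text{for all }t\geq0.
\]
With a solution we associate
\[
 n(t)=f_t(\R^d),\qquad u(t)=\frac1{n(t)}\int|v|\dd f_t,\qquad s(t)=\int_0^tn(t')\dd t'.
\]
For $s=s(t)$ we set $p_s=f_t/n(t)$, and we denote by $q_s$ the image of $p_s$ under $v\mapsto sv$.
\end{definition}

\begin{proposition}\label{Prop:existence}
Under \eqref{eq:A0} there is exactly one solution. It is even, it is isotropic if $\fin$ is isotropic, and $s(t)\to\infty$ as $t\to\infty$.
\end{proposition}

A \emph{profile} is a probability density $F$ with finite first moment which solves
\begin{equation}\label{eq:profile}
 \dv(vF)=(\kappa-K*F)F
\end{equation}
in the sense of distributions for some $\kappa>0$. It gives the self-similar solution $s^{d-\kappa}F(sv)$ of \eqref{eq:BA}, where $s=(1+(1+\kappa)t)^{1/(1+\kappa)}$. Our first theorem solves this eigenvalue problem in the isotropic class.

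\begin{theorem}\label{Thm:profile}
For every $d\geq1$ and $\nu>0$ there is exactly one isotropic profile $F_\nu$ such that $|v|^{d-\nu}F_\nu(v)$ has a finite positive limit at $v=0$. There are no other isotropic profiles. The function $F_\nu$ decays exponentially, and its eigenvalue is
\begin{equation}\label{eq:kappa}
 \kappa_\nu=\iint|v-w|F_\nu(v)F_\nu(w)\dd v\dd w=\nu+\int|v|F_\nu(v)\dd v.
\end{equation}
\end{theorem}

We define $\xi_\nu=\kappa_\nu/(1+\kappa_\nu)$. The next theorem is the main result.

\begin{theorem}\label{Thm:convergence}
Assume \eqref{eq:A0} and either \eqref{eq:A1} or \eqref{eq:A2}. Then $q_s\to F_\nu$ as $s\to\infty$, weakly and with all moments, and
\begin{equation}\label{eq:exponents}
 \lim_{t\to\infty}\frac{t\,n'(t)}{n(t)}=-\xi_\nu,\qquad
 \lim_{t\to\infty}t\,n(t)u(t)=\frac{\kappa_\nu-\nu}{1+\kappa_\nu}.
\end{equation}
In particular, $n(t)=t^{-\xi_\nu+o(1)}$ and $u(t)=t^{\xi_\nu-1+o(1)}$. Under \eqref{eq:A2} there is $c>0$ such that the densities satisfy $\sup_v\ee^{c|v|}|q_s(v)-F_d(v)|\to0$.
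\end{theorem}

For isotropic data, condition \eqref{eq:A1} is also necessary, and a slightly stronger condition yields pure power laws.

\begin{theorem}\label{Thm:sharp}
Let $\fin$ be isotropic and satisfy \eqref{eq:A0}.
\begin{enumerate}[(i)]
\item If $q_s$ converges weakly to a probability measure other than $\delta_0$, then \eqref{eq:A1} holds for some $\nu\in(0,\infty)$.
\item Let $\m(r)=m_*r^\nu(1+O(r^\delta))$ as $r\to0$, where $m_*,\nu>0$ and $0<\delta<1$. Then the Kantorovich distance between $q_s$ and $F_\nu$ is $O(s^{-\delta})$, and there is $n_*>0$ such that
\[
 n(t)=n_*t^{-\xi_\nu}\bigl(1+O(t^{-\delta(1-\xi_\nu)})\bigr).
\]
\end{enumerate}
\end{theorem}

Part (i) is modelled on the description of domains of attraction given by Menon and Pego \cite{MeP04} for the solvable coagulation kernels.

\begin{remark}
The prediction \eqref{eq:hyp} was made for isotropic data, and the theorems above settle it. We do not treat data without a centre of symmetry, for which the limiting velocity is an additional unknown. We also make no claim about \eqref{eq:PBA} with $\alpha<1$.
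\end{remark}

\subsection{Outline of the article}

Section~\ref{Sec:moments} gives uniform moment bounds for $q_s$. In Section~\ref{Sec:existence} we prove Proposition~\ref{Prop:existence} and extract limits of rescaled solutions. The functional inequality of Section~\ref{Sec:inequality} identifies every isotropic limit, and Section~\ref{Sec:isotropy} shows that the limits arising from \eqref{eq:A2} are isotropic. The three theorems are deduced in Section~\ref{Sec:convergence}. As an example, Section~\ref{Sec:example} gives explicit bounds on $\xi_d$, which confirm the high-dimensional asymptotics of \cite{KrS01}.

The letters $c,C$ denote positive constants which may depend on $d$ and on the solution under consideration, but not on time or velocity. We write $g\asymp h$ if $ch\leq g\leq Ch$. Radial functions of $v$ are also regarded as functions of $r=|v|$.

\section{Moment estimates}\label{Sec:moments}

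We use $s$ as the time variable. For a probability measure $p$ let
\[
 \cK[p](v)=\int\bigl(|v-w|-|w|\bigr)\,p(\mathrm{d}w).
\]
The integrand is continuous in $w$ and bounded by $|v|$. The function $\cK[p]$ is convex and $1$-Lipschitz. If $p$ is even, then so is $\cK[p]$, and $|v-w|+|v+w|\geq2\max\{|v|,|w|\}$ gives
\begin{equation}\label{eq:K}
 \int(|v|-|w|)_+\,p(\mathrm{d}w)\leq\cK[p](v)\leq|v|.
\end{equation}
Every solution satisfies
\begin{equation}\label{eq:W}
 W_s=\int_0^s\cK[p_{s'}]\dd s',\qquad p_s=\frac{\ee^{-W_s}\fin}{Z_s},\qquad Z_s=\int\ee^{-W_s}\dd\fin,
\end{equation}
where the first identity defines $W_s$. The original variables are recovered from
\begin{equation}\label{eq:time}
 \frac{\mathrm{d}\log n}{\mathrm{d}s}=-\cE(s),\qquad\frac{\mathrm{d}t}{\mathrm{d}s}=\frac1n,\qquad
 \cE(s)=\iint|v-w|\,p_s(\mathrm{d}v)p_s(\mathrm{d}w).
\end{equation}

In this section we assume \eqref{eq:A1} or \eqref{eq:A2} and consider the solution from Proposition~\ref{Prop:existence}, whose proof does not use the estimates below. Then $W_s$ is even and convex, it increases with $s$, and $0\leq W_s\leq s|v|$.

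Let $\pi_s$ be the image of $\fin/\m(1/s)$ under $v\mapsto sv$. Under either assumption we have $\m(2r)\leq C\m(r)$ for all $r>0$, and
\begin{equation}\label{eq:pi}
 \pi_s(B_r)\leq C(1+r)^C,\qquad \pi_s\longrightarrow c\,|v|^{\nu-d}\dd v\quad\text{vaguely as }s\to\infty.
\end{equation}

\begin{lemma}\label{Lem:moments}
For $s\geq2$ we have
\begin{equation}\label{eq:apriori}
 cs|v|-C\leq W_s(v)\leq s|v|,\qquad Z_s\asymp\m(1/s),\qquad q_s\leq C\ee^{-c|v|}\pi_s.
\end{equation}
In particular, every moment of $q_s$ is bounded uniformly in $s\geq2$.
\end{lemma}

\begin{proof}
Let $P_s(r)=p_s(B_r)$ and $r_s=\min\{r:P_s(r)\geq1/2\}$. We first show that $r_s$ is bounded for $s\geq1$. By \eqref{eq:K} we have $W_s\geq W_1\geq|v|-C$. We may therefore differentiate $\cE$ under the integral, which gives
\[
 \cE'(s)=-2\int\bigl(K*p_s-\cE(s)\bigr)^2\dd p_s\leq0.
\]
Since $\cK[p_s]\geq0$, it follows that $r_s\leq2\int|v|\dd p_s\leq2\cE(s)\leq2\cE(1)=:R_0$.

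Next we claim that
\begin{equation}\label{eq:doubling}
 P_s(r/2)\geq cP_s(r)\qquad\text{for }r\leq R_0.
\end{equation}
Under \eqref{eq:A1} the function $\ee^{-W_s}$ is radially non-increasing. Its $\fin$-average over $B_{r/2}$ is thus at least its average over $B_r$, and \eqref{eq:doubling} follows from $\m(r)\leq C\m(r/2)$. Under \eqref{eq:A2} we choose $\vartheta\in(0,1/2]$ such that the density of $\fin$ is bounded below on $B_{\vartheta R_0}$. Since $W_s(\vartheta v)\leq W_s(v)$, we get
\[
 \int_{B_r}\ee^{-W_s}\dd\fin\leq C\vartheta^{-d}\int_{B_{\vartheta r}}\ee^{-W_s}\dd v\leq C\int_{B_{r/2}}\ee^{-W_s}\dd\fin.
\]

From \eqref{eq:K} and \eqref{eq:doubling} we obtain, for $s\geq1$,
\[
 -\frac{\mathrm{d}}{\mathrm{d}s}\log Z_s=\int\cK[p_s]\dd p_s\geq\int_0^\infty P_s(1-P_s)\dd r\geq\int_{r_s/2}^{r_s}P_s(1-P_s)\dd r\geq cr_s.
\]
If $Z_s>2\m(r)$, then $P_s(r)\leq\m(r)/Z_s<1/2$ and hence $r_s>r$. The times $s\geq1$ at which $2\m(r)<Z_s\leq2\m(2r)$ therefore form an interval of length at most $C/r$. We sum this over the radii $r,2r,4r,\dots$ and use $Z_s\leq1$. This shows that $Z_s\leq2\m(r)$ for $s\geq1+C/r$, and consequently $Z_s\leq C\m(1/s)$ for $s\geq1$.

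On the other hand, $W_s\leq1$ on $B_{1/s}$. Thus $Z_s\geq\ee^{-1}\m(1/s)$ and $P_s(1/s)\geq c$ for $s\geq1$. Using \eqref{eq:K} again, we find for $s\geq2$ that
\[
 W_s(v)\geq\int_{s/2}^sP_{s'}(1/s')\,(|v|-2/s)_+\dd s'\geq cs|v|-C.
\]
The bound on $q_s$ follows from \eqref{eq:W}, and the bound on its moments from \eqref{eq:pi}.
\end{proof}

\section{Existence of solutions and of scaling limits}\label{Sec:existence}

\subsection{Existence of a global solution}

\begin{proof}[Proof of Proposition~\ref{Prop:existence}]
Consider the Banach space of continuous functions with finite norm $\|W\|=\sup_{v\neq0}|W(v)|/|v|$. For $W$ bounded below, let $p[W]$ be the normalisation of $\ee^{-W}\fin$. On each set $\{W\geq-C,\ \|W\|\leq C\}$ the map $W\mapsto p[W]$ is Lipschitz in total variation, since $\fin$ has a first moment. Hence $W\mapsto\cK[p[W]]$ is Lipschitz on this set.

By \eqref{eq:K}, the Picard iterates for \eqref{eq:W} started from zero are even and satisfy $0\leq W_s\leq s|v|$. They are radial if $\fin$ is isotropic. They converge on every bounded interval and yield a solution of \eqref{eq:W} on $[0,\infty)$. Define $n$ and $t$ by \eqref{eq:time}, with $n=1$ and $t=0$ at $s=0$. Since $0<n\leq1$, the map $s\mapsto t$ is a bijection of $[0,\infty)$. The family $f_t=np_s$ is a solution.

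Conversely, any solution of \eqref{eq:BA} satisfies \eqref{eq:W} with $\|W_s\|\leq s$ and $W_{s(t)}\geq-t\int|w|\dd\fin$. Uniqueness follows from Gr\"onwall's inequality and \eqref{eq:time}.
\end{proof}

\subsection{Existence of scaling limits}

\begin{definition}
A \emph{limit solution} of index $\nu>0$ is a continuous function $(s,v)\mapsto W_s(v)$ on $(0,\infty)\times\R^d$, even in $v$, such that for all $s>0$
\[
 W_s\geq cs|v|-C,\qquad W_s=\int_0^s\cK[p_{s'}]\dd s',
\]
where $p_s$ is the probability density proportional to $|v|^{\nu-d}\ee^{-W_s(v)}$.
\end{definition}

A limit solution satisfies $0\leq W_s\leq s|v|$, and therefore
\begin{equation}\label{eq:limit}
 cs^\nu|v|^{\nu-d}\ee^{-s|v|}\leq p_s(v)\leq Cs^\nu|v|^{\nu-d}\ee^{-cs|v|}\qquad\text{for all }s>0.
\end{equation}

\begin{lemma}\label{Lem:compact}
Assume \eqref{eq:A1} or \eqref{eq:A2}. Every sequence $\lambda_l\to\infty$ has a subsequence along which $W^l_s(v)=W_{\lambda_ls}(v/\lambda_l)$ converges locally uniformly to a limit solution of index $\nu$. Under \eqref{eq:A1} the limit is radial.
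\end{lemma}

\begin{proof}
By scaling, $W^l_s=\int_0^s\cK[p^l_{s'}]\dd s'$, where $p^l_s$ is the normalisation of $\ee^{-W^l_s}\pi_{\lambda_l}$. Thus $W^l$ is $s$-Lipschitz in $v$ and $|v|$-Lipschitz in $s$, and a subsequence converges by the Arzel\`a--Ascoli theorem. Lemma~\ref{Lem:moments} gives $W^l_s\geq cs|v|-C$ as soon as $\lambda_ls\geq2$. Together with \eqref{eq:pi}, this shows that $p^l_s$ converges weakly to the required density for every $s>0$. We pass to the limit in the integral equation by dominated convergence.
\end{proof}

\section{A functional inequality}\label{Sec:inequality}

In this section all measures are isotropic and $\nu>0$ is fixed. For a unit vector $e$, the mean of $|re-\omega|$ over $\omega\in\mathbb{S}^{d-1}$ is a convex function of $r$. Its right derivative $k$ increases from $k(0)=0$ to $k(\infty)=1$. If $p$ has no atom at zero and $P(r)=p(B_r)$, then the right derivative of $\cK[p]$ is
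\begin{equation}\label{eq:M}
 \partial_r\cK[p](r)=\int k(r/|w|)\,p(\mathrm{d}w)=\int_0^\infty P(r/z)\dd k(z)=:\cM P(r).
\end{equation}
The operator $\cM$ is linear, preserves order and commutes with dilations.

Let $\cG$ be the set of bounded non-decreasing functions $G\colon(0,\infty)\to(0,\infty)$. For $G\in\cG$, let $P[G]$ be the distribution function of the probability density on $(0,\infty)$ proportional to $r^{\nu-1}\exp(-\int_0^rG)$. We set
\[
 \cA[G]=\cM P[G],\qquad\cT G(r)=\int_0^1\cA[G](zr)\dd z,\qquad G^\lambda(r)=\lambda G(\lambda r).
\]

\begin{lemma}\label{Lem:order}
Let $G,H\in\cG$.
\begin{enumerate}[(i)]
\item If $G\leq H$, then $\cA[G]\leq\cA[H]$.
\item For $\lambda>0$ we have $\cA[G^\lambda](r)=\cA[G](\lambda r)$.
\item For $\lambda\geq1$ we have $\cA[G](r)\leq\cA[G](\lambda r)\leq\lambda^\nu\cA[G](r)$. The same holds for $\cT G$.
\item The ratio $\cT G/\cT H$ is bounded.
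\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to check the corresponding statements for $P[G]$. In (i), the ratio of the density of $P[H]$ to that of $P[G]$ is non-increasing, so that $P[G]\leq P[H]$. Statement (ii) is a change of variables. The same change of variables gives (iii), because $\exp(-\int_0^rG)$ decreases. Finally, $P[G](r)$ is comparable to $\min\{1,r^\nu\}$ for each $G$, which gives (iv).
\end{proof}

The factor $\lambda$ in front of $G^\lambda$ is absent from the right-hand side of (ii). This is the source of contraction. To exploit it we use the following variant of Thompson's metric \cite{Tho63}:
\[
 D(G,H)=\inf\{\log\lambda:\ \lambda\geq1,\ G\leq H^\lambda,\ H\leq G^\lambda\}.
\]

\begin{lemma}\label{Lem:fixed}
We have $D(\cT G,\cT H)\leq\frac{\nu}{1+\nu}D(G,H)$. The map $\cT$ has exactly one fixed point $G_\nu\in\cG$, and $\cT^lG\to G_\nu$ uniformly for every $G\in\cG$.
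\end{lemma}

\begin{proof}
Let $G\leq H^\lambda$ with $\lambda\geq1$, and put $\lambda'=\lambda^{\nu/(1+\nu)}$. Lemma~\ref{Lem:order} gives
\[
 \cT G(r)\leq\cT H(\lambda r)\leq(\lambda/\lambda')^\nu\,\cT H(\lambda'r)=(\cT H)^{\lambda'}(r).
\]
This proves the inequality. For functions with the growth property (iii) we have
\[
 D(G,H)\leq\|\log G-\log H\|_\infty\leq(1+\nu)D(G,H).
\]
By (iv), any two functions in the range of $\cT$ are at finite distance. Hence $(\log\cT^lG)_{l\geq1}$ is uniformly Cauchy. Since $\cT^lG\leq1$, the iterates converge uniformly to an element of $\cG$ with property (iii). The contraction inequality shows that this limit is a fixed point and that there is no other.
\end{proof}

We write $V_\nu(r)=\int_0^rG_\nu$ and $A=\cA[G_\nu]$. The fixed point equation is equivalent to
\begin{equation}\label{eq:family}
 G_\nu^\sigma(r)=\int_0^\sigma A(\sigma'r)\dd\sigma'\qquad\text{for all }\sigma>0.
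\end{equation}
By Lemma~\ref{Lem:order}(iii), it follows for $\ell\geq0$ that
\begin{equation}\label{eq:increment}
 \ell A(\sigma r)\leq G_\nu^{\sigma+\ell}(r)-G_\nu^\sigma(r)\leq\ell(1+\ell/\sigma)^\nu A(\sigma r).
\end{equation}

Now let $W$ be a radial limit solution, or the solution of \eqref{eq:W} under \eqref{eq:A1}. We put $P_s(r)=p_s(B_r)$ and $G_s=\partial_rW_s=\int_0^s\cM P_{s'}\dd s'$. We compare $G_s$ with the self-similar solution $G_\nu^s$ by means of
\[
 \sigma_+(s)=\inf\{\sigma:G_s\leq G_\nu^\sigma\},\qquad
 \sigma_-(s)=\sup\{\sigma:G_s\geq G_\nu^\sigma\},\qquad
 \Delta(s)=\max_\pm\Bigl|\frac{\sigma_\pm(s)}s-1\Bigr|.
\]

\begin{proposition}\label{Prop:inequality}
Let $I\subset(0,\infty)$ be an interval and let $\eps\colon I\to[0,1)$ be continuous. Assume that
\begin{equation}\label{eq:eps}
 G_s\asymp G_\nu^s\quad\text{and}\quad|P_s-P[G_s]|\leq\eps(s)P[G_s]\qquad\text{for }s\in I.
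\end{equation}
Then $\Delta$ is bounded on $I$, and for $s_1<s_2$ in $I$ we have
\begin{equation}\label{eq:inequality}
 s_2\Delta(s_2)\leq s_1\Delta(s_1)+\int_{s_1}^{s_2}\eps(s)\dd s.
\end{equation}
\end{proposition}

In the time variable $\tau=\log s$, this is the integrated form of $\frac{\mathrm{d}}{\mathrm{d}\tau}\Delta\leq-\Delta+\eps$.

\begin{proof}
For $c\leq1\leq C$ we have $G_\nu^{cs}\leq cG_\nu^s$ and $CG_\nu^s\leq G_\nu^{Cs}$. Hence $cs\leq\sigma_-\leq\sigma_+\leq Cs$, and $\Delta$ is bounded. By \eqref{eq:family}, the infimum and the supremum defining $\sigma_\pm$ are attained. Both functions are non-decreasing, because $G_s$ increases with $s$.

Let $s\leq s'\leq s+h$ and $\lambda=\sigma_+(s+h)/\sigma_+(s)$. Lemma~\ref{Lem:order} and \eqref{eq:eps} give
\[
 (1-\eps(s'))\,A(\sigma_-(s)r)\leq\cM P_{s'}(r)\leq(1+\eps(s'))\,\lambda^\nu A(\sigma_+(s)r).
\]
We integrate in $s'$ and compare with \eqref{eq:increment}. The upper bound yields
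\[
 0\leq\sigma_+(s+h)-\sigma_+(s)\leq\lambda^\nu\int_s^{s+h}(1+\eps)\dd s'.
\]
Thus $\sigma_+$ is locally Lipschitz, and $\sigma_+'\leq1+\eps$ almost everywhere. The lower bound yields $\sigma_-(s+h)\geq\sigma_-(s)+\ell$, where $\ell$ is defined by
\[
 \ell\bigl(1+\ell/\sigma_-(s)\bigr)^\nu=\int_s^{s+h}(1-\eps)\dd s'.
\]
Thus $\sigma_-'\geq1-\eps$ almost everywhere. The increment of a non-decreasing function is at least the integral of its derivative. Therefore both $\sigma_+(s)-s$ and $s-\sigma_-(s)$ grow by at most $\int_{s_1}^{s_2}\eps$ on $[s_1,s_2]$. Their maximum is $s\Delta(s)$.
\end{proof}

\begin{lemma}\label{Lem:radial}
Every radial limit solution of index $\nu$ is given by $W_s(v)=V_\nu(s|v|)$.
\end{lemma}

\begin{proof}
By \eqref{eq:limit} we have $P_s(r)\asymp\min\{1,(sr)^\nu\}\asymp P[G_\nu](sr)$. Applying $\cM$ and integrating in $s$, we obtain $G_s\asymp G_\nu^s$ from \eqref{eq:family}. Moreover $P_s=P[G_s]$. Thus Proposition~\ref{Prop:inequality} applies on $(0,\infty)$ with $\eps=0$. Letting $s_1\to0$ in \eqref{eq:inequality} gives $\Delta\equiv0$.
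\end{proof}

\section{Isotropy of limit solutions}\label{Sec:isotropy}

The aim of this section is the following statement.

\begin{proposition}\label{Prop:isotropy}
Every limit solution of index $\nu=d$ is radial.
\end{proposition}

For $d=1$ this holds by definition, so we fix $d\geq2$ and a limit solution of index $d$. We shall write $p_s$ as a mixture of log-concave densities whose logarithmic Hessians lie between two effective conductances of a random tree. We then show that the gap between these bounds closes. The representation of a non-Gaussian interaction by random conductances is known from gradient Gibbs measures, see \cite{BiS11}. For electrical networks we refer to \cite{LyP16}.

We need two classical inequalities. Let $\ee^{-\Psi}$ be a probability density with $\Psi\in C^2(\R^d)$ and $0<\nabla^2\Psi\leq b\,\mathrm{Id}$, where $b\in(0,\infty]$. Then its covariance matrix $\Sigma$ satisfies
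\begin{equation}\label{eq:BL}
 b^{-1}\,\mathrm{Id}\leq\Sigma\leq\int(\nabla^2\Psi)^{-1}\ee^{-\Psi}\dd v.
\end{equation}
The upper bound is the Brascamp--Lieb inequality \cite[Theorem~4.1]{BrL76}. The lower bound is the Cram\'er--Rao inequality: for a unit vector $e$, the covariance of $v\cdot e$ and $\partial_e\Psi$ equals one, while $\int(\partial_e\Psi)^2\ee^{-\Psi}=\int\partial_e^2\Psi\,\ee^{-\Psi}\leq b$.

\subsection{A random network}

With $\Pi(\mathrm{d}a)=(2\pi)^{-1/2}a^{-3/2}\dd a$ on $(0,\infty)$ we have
\begin{equation}\label{eq:sub}
 |z|=\int\bigl(1-\ee^{-a|z|^2/2}\bigr)\,\Pi(\mathrm{d}a),\qquad\frac1{|z|}=\int a\,\ee^{-a|z|^2/2}\,\Pi(\mathrm{d}a).
\end{equation}
Since $d\geq2$, the bounds \eqref{eq:limit} show that $W_s\in C^2$, with
\[
 \nabla^2W_s(v)=\int_0^s\!\!\int\Bigl(\mathrm{Id}-\frac{z\otimes z}{|z|^2}\Bigr)\frac{p_{s'}(v-z)}{|z|}\dd z\dd s'.
\]
Let $h(s,v)>0$ be the smallest eigenvalue of this matrix. Restricting the integral to $s'\geq s/2$ and $|z|\leq1/s$, we find
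\begin{equation}\label{eq:h}
 h(s,v)\geq cs^2\qquad\text{for }|v|\leq1/s.
\end{equation}

We define a branching process in which each vertex has a time and a velocity. The children of a vertex of type $(s,v)$ are the points $(a_i,s_i,X_i)$ of a Poisson process on $(0,\infty)\times(0,s)\times\R^d$ with intensity
\begin{equation}\label{eq:intensity}
 \ee^{-a|v-w|^2/2}\,\Pi(\mathrm{d}a)\dd s'\,p_{s'}(w)\dd w.
\end{equation}
The child $i$ has type $(s_i,X_i)$, and $a_i$ is the conductance of the edge leading to it. There are countably infinitely many children, which we list by decreasing $a_i$. Given their types, vertices reproduce independently. The root has a fixed time $s$ and a velocity $X$ with density $p_s$.

Let $\theta_j$ be the record of all times and conductances up to generation $j$, \emph{with the velocities erased}. A superscript $(i)$ indicates the same quantity for the subtree rooted at $i$. Put $\phi(a,b)=(1/a+1/b)^{-1}$, which is increasing and concave in $b$. We define $\ub_0=\infty$, $\lb_0=h(s,X)$ and
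\begin{equation}\label{eq:recursion}
 \ub_{j+1}=\sum_i\phi\bigl(a_i,\ub_j^{(i)}\bigr),\qquad
 \lb_{j+1}=\sum_i\phi\bigl(a_i,\lb_j^{(i)}\bigr),
\end{equation}
where the sums run over the children of the root. These are the series and parallel laws for conductances. Note that $\ub_j$ is a function of $\theta_j$.

\begin{lemma}\label{Lem:one}There is $M>1$ such that for all $s>0$ and $v\in\R^d$
\[
 \E[\ub_1\mid X=v]\cdot\E[1/\lb_1\mid X=v]\leq M.
\]
Both factors are finite.
\end{lemma}

\begin{proof}
Let $\omega=\min\{s,1/|v|\}$. Since $\ub_1=\sum_ia_i$, we obtain from \eqref{eq:sub} and \eqref{eq:limit} that
\[
 \E[\ub_1\mid X=v]=\int_0^s\!\!\int\frac{p_{s'}(w)}{|v-w|}\dd w\dd s'\leq Cs\omega.
\]
To bound $\lb_1$ from below, we keep only the children with $s_i\geq s/2$, $|X_i|\leq1/s$ and $a_i\leq\omega^2$. For these, \eqref{eq:h} gives $\phi(a_i,h(s_i,X_i))\geq ca_i$. Moreover $a_i|v-X_i|^2\leq4$. By \eqref{eq:limit}, their conductances form a Poisson process with intensity at least $cs\,a^{-3/2}$ on $(0,\omega^2)$. Hence, for $\lambda>0$,
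\[
 \E[\ee^{-\lambda\lb_1}\mid X=v]\leq\exp\Bigl(-cs\int_0^{\omega^2}(1-\ee^{-c\lambda a})a^{-3/2}\dd a\Bigr)
 \leq\exp\bigl(-cs\min\{\lambda\omega,\sqrt\lambda\}\bigr).
\]
Integration in $\lambda$ gives $\E[1/\lb_1\mid X=v]\leq C((s\omega)^{-1}+s^{-2})\leq C/(s\omega)$.
\end{proof}

\begin{lemma}\label{Lem:posterior}
Given $\theta_j$, the velocity $X$ has a density $\ee^{-\Psi}$, where $\Psi=\Psi_{\theta_j}$ is even, belongs to $C^2$ and has a positive definite Hessian. Almost surely,
\begin{equation}\label{eq:posterior}
 \E[\lb_j\mid\theta_j,X]\,\mathrm{Id}\leq\nabla^2\Psi(X)\qquad\text{and}\qquad\nabla^2\Psi\leq\ub_j\,\mathrm{Id}\ \text{ on }\R^d.
\end{equation}
\end{lemma}

\begin{proof}
For $j=0$ we take $\Psi=-\log p_s$. Assume the statement for $j$ and all root times. Let $Q_{s'}$ be the law of $\theta_j$ when the root time is $s'$. Given $X=v$, the points $(a_i,s_i,\theta_j^{(i)},X_i)$ form a Poisson process with intensity
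\begin{equation}\label{eq:marked}
 \ee^{-a|v-w|^2/2-\Psi_\theta(w)}\,\Pi(\mathrm{d}a)\dd s'\,Q_{s'}(\mathrm{d}\theta)\dd w.
\end{equation}
This follows from \eqref{eq:intensity} and the marking theorem. We set
\[
 \Lambda_{a,\theta}(v)=-\log\int\ee^{-a|v-w|^2/2-\Psi_\theta(w)}\dd w.
\]
This function is smooth and even. Its Hessian is $a\,\mathrm{Id}-a^2\Sigma$, where $\Sigma$ is the covariance of the probability measure $\gamma_{a,\theta,v}$ proportional to the integrand. Let $\beta_\theta(w)>0$ be the smallest eigenvalue of $\nabla^2\Psi_\theta(w)$. Since $a-a^2/(a+b)=\phi(a,b)$, the inequalities \eqref{eq:BL} yield
\begin{equation}\label{eq:message}
 \Bigl(\int\phi(a,\beta_\theta)\dd\gamma_{a,\theta,v}\Bigr)\mathrm{Id}\leq\nabla^2\Lambda_{a,\theta}(v)\leq\phi\bigl(a,\ub_j(\theta)\bigr)\,\mathrm{Id}.
\end{equation}
In particular, $\Lambda_{a,\theta}$ is convex. Being even, it is minimal at zero.

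Given $X=v$, the record $\theta_{j+1}$ is a Poisson process with intensity
\[
 \mu_v=\ee^{-\Lambda_{a,\theta}(v)}\,\Pi(\mathrm{d}a)\dd s'\,Q_{s'}(\mathrm{d}\theta)\leq\mu_0.
\]
By \eqref{eq:sub}, the total mass of $\mu_0-\mu_v$ is
\[
 \int_0^s\Bigl(\iint\bigl(\ee^{-a|w|^2/2}-\ee^{-a|v-w|^2/2}\bigr)p_{s'}(w)\dd w\,\Pi(\mathrm{d}a)\Bigr)\dd s'=W_s(v).
\]
Write $\Lambda_i$ for the function $\Lambda$ belonging to the child $i$. A comparison of Laplace functionals shows that the Poisson law with intensity $\mu_v$ has the density
\[
 \exp\Bigl(W_s(v)-\sum_i\bigl(\Lambda_i(v)-\Lambda_i(0)\bigr)\Bigr)
\]
with respect to the one with intensity $\mu_0$. In Bayes' formula the factor $\ee^{W_s(v)}$ cancels against $p_s(v)$. Thus
\[
 \Psi_{\theta_{j+1}}=\sum_i\bigl(\Lambda_i-\Lambda_i(0)\bigr)+\text{const}.
\]
We have $\nabla\Lambda_i(0)=0$ and $0<\nabla^2\Lambda_i\leq a_i\,\mathrm{Id}$, and $\sum_ia_i<\infty$ almost surely by Lemma~\ref{Lem:one}. The series therefore converges locally in $C^2$. The upper bound in \eqref{eq:posterior} follows from \eqref{eq:message} and \eqref{eq:recursion}.

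By \eqref{eq:marked}, the law of $X_i$ given $\theta_{j+1}$ and $X=v$ is $\gamma_{a_i,\theta_j^{(i)},v}$. The induction hypothesis and the concavity of $\phi(a_i,\cdot)$ then bound the left-hand side of \eqref{eq:message} for the child $i$ from below by $\E[\phi(a_i,\lb_j^{(i)})\mid\theta_{j+1},X=v]\,\mathrm{Id}$. Summation over $i$ completes the induction.
\end{proof}

\subsection{Contraction along the generations}

Let $\rho=\frac1d\E|X|^2$ and $\rho_j=\E[1/\ub_j]$. Since $\Psi$ is even, we have $\E[X\mid\theta_j]=0$. Hence \eqref{eq:BL}, Lemma~\ref{Lem:posterior} and Jensen's inequality give
\begin{equation}\label{eq:sandwich}
 \rho_j\leq\rho\leq\E[1/\lb_j]\qquad\text{for all }j.
\end{equation}

\begin{lemma}\label{Lem:gap}
For $j\geq1$ we have $\rho-\rho_{j+1}\leq(1-1/M)(\rho-\rho_j)$.
\end{lemma}

\begin{proof}
Let $\cF_j$ be the $\sigma$-algebra generated by the generations up to $j$, including their velocities. Consider numbers $r=(r_i)$ in $[0,\infty)$, indexed by the vertices of generation $j$. We run the recursion \eqref{eq:recursion} from the values $1/r_i$ at these vertices and denote the resulting value at the root by $1/R(r)$. Then
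\[
 1/\ub_j=R(0),\qquad1/\ub_{j+1}=R\bigl((1/\ub_1^{(i)})_i\bigr),\qquad1/\lb_{j+1}=R\bigl((1/\lb_1^{(i)})_i\bigr).
\]
The function $R$ is non-decreasing. We use that $1/R$ is concave in the conductances $1/r_i$, while $R$ is concave in the resistances $r_i$. Both facts, and the corresponding Jensen inequalities, follow generation by generation. The first is a consequence of the concavity of $\phi(a,\cdot)$. The second is a consequence of the identity
\[
 \Bigl(\sum_i\frac1{1/a_i+r_i}\Bigr)^{-1}=\inf\Bigl\{\sum_ix_i^2(1/a_i+r_i):\ x_i\geq0,\ \sum_ix_i=1\Bigr\}.
\]

Put $r_i^*=1/\E[\ub_1^{(i)}\mid\cF_j]$. Concavity in the conductances gives
\[
 \E[1/\ub_{j+1}\mid\cF_j]\geq1/\E[\ub_{j+1}\mid\cF_j]\geq R(r^*).
\]
By Lemma~\ref{Lem:one} we have $\E[1/\lb_1^{(i)}\mid\cF_j]\leq Mr_i^*$. Using concavity in the resistances twice, we obtain
\[
 \E[1/\lb_{j+1}\mid\cF_j]\leq R(Mr^*)\leq R(0)+M\bigl(R(r^*)-R(0)\bigr).
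\]
We take expectations and apply \eqref{eq:sandwich}. This yields $\rho\leq\rho_j+M(\rho_{j+1}-\rho_j)$, which is the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:isotropy}]
For $j\geq1$ let $\Psi=\Psi_{\theta_j}$ and $Y_j=X-\nabla\Psi(X)/\ub_j$. Integration by parts gives
\[
 \E[X\cdot\nabla\Psi(X)\mid\theta_j]=d,\qquad
 \E[|\nabla\Psi(X)|^2\mid\theta_j]=\E[\operatorname{tr}\nabla^2\Psi(X)\mid\theta_j]\leq d\,\ub_j.
\]
Hence $\E|Y_j|^2\leq d(\rho-\rho_j)$, and this tends to zero by Lemma~\ref{Lem:gap}.

Let $J$ be an antisymmetric matrix and $g\in C_c^\infty(\R^d)$. The vector field $\ee^{-\Psi}J\nabla\Psi$ has zero divergence. Therefore $\E[J\nabla\Psi(X)\cdot\nabla g(X)\mid\theta_j]=0$, and
\[
 \int Jv\cdot\nabla g(v)\,p_s(v)\dd v=\E[JY_j\cdot\nabla g(X)]\longrightarrow0\qquad\text{as }j\to\infty.
\]
The left-hand side does not depend on $j$, so it vanishes. Thus $p_s$ is invariant under rotations, and $W_s$ is radial.
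\end{proof}

\section{Existence of the profiles and convergence}\label{Sec:convergence}

\begin{proof}[Proof of Theorem~\ref{Thm:profile}]
Let $F_\nu$ be the probability density proportional to $|v|^{\nu-d}\ee^{-V_\nu(|v|)}$. It decays exponentially, because $G_\nu$ is positive and non-decreasing. By \eqref{eq:M}, the equation $G_\nu=\cT G_\nu$ means that $rV_\nu'(r)=\cK[F_\nu](r)$. Hence $F_\nu$ solves \eqref{eq:profile} with $\kappa=\nu+\int|v|F_\nu$. No term supported at the origin appears, since $|v|^dF_\nu(v)\to0$ there. Integration of \eqref{eq:profile} over $\R^d$ gives the other identity in \eqref{eq:kappa}.

Conversely, let $F$ be an isotropic profile and put $\nu=\kappa-\int|v|F$. On $(0,\infty)$, equation \eqref{eq:profile} reads $(r^dF)'=(\nu-\cK[F])r^{d-1}F$. Thus
\[
 F(r)=c\,r^{\nu-d}\exp\Bigl(-\int_0^rG\Bigr),\qquad\text{where }G(r)=\frac{\cK[F](r)}r.
\]
Integrability at zero forces $\nu>0$. By \eqref{eq:K} and the convexity of $\cK[F]$ we have $G\in\cG$, and \eqref{eq:M} shows that $G=\cT G$. Lemma~\ref{Lem:fixed} gives $F=F_\nu$.
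\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:convergence}]
The limit solutions provided by Lemma~\ref{Lem:compact} are radial. Under \eqref{eq:A2} this follows from Proposition~\ref{Prop:isotropy}. By Lemma~\ref{Lem:radial} they all equal $V_\nu(s|v|)$. Consequently,
\[
 \widetilde W_s(v):=W_s(v/s)\longrightarrow V_\nu(|v|)\qquad\text{locally uniformly as }s\to\infty.
\]
The measure $q_s$ is the normalisation of $\ee^{-\widetilde W_s}\pi_s$. By \eqref{eq:pi} and \eqref{eq:apriori} it converges to $F_\nu$ weakly and with all moments. Under \eqref{eq:A2} the densities converge locally uniformly and are bounded by $C\ee^{-c|v|}$. This gives the weighted uniform convergence, with a smaller value of $c$.

In particular, \eqref{eq:kappa} shows that $s\cE(s)\to\kappa_\nu$ and $su\to\kappa_\nu-\nu$. By \eqref{eq:time} we have
\[
 \frac{\mathrm{d}}{\mathrm{d}t}\frac sn=1+s\cE(s)\longrightarrow1+\kappa_\nu,
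\]
so that $tn/s\to1/(1+\kappa_\nu)$. Since $n'(t)=-n^2\cE$, both limits in \eqref{eq:exponents} follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:sharp}]
(i) Let $q_s\to q\neq\delta_0$. Rescaling \eqref{eq:W}, we find
\[
 \widetilde W_s(v)=\int_0^1\cK[q_{zs}](zv)\,\frac{\mathrm{d}z}z,
\]
and the integrand with respect to $\mathrm{d}z$ is bounded by $|v|$. Hence the $1$-Lipschitz functions $\widetilde W_s$ converge locally uniformly to some $V$. For all but countably many $r>0$ we obtain
\[
 \frac{\m(r/s)}{Z_s}=\int_{B_r}\ee^{\widetilde W_s}\dd q_s\longrightarrow\chi(r):=\int_{B_r}\ee^V\dd q<\infty.
\]
Since $\chi(r)>0$ for large $r$, the function $\m$ is positive on $(0,\infty)$. Moreover, $\m(\lambda r)/\m(r)$ has a finite positive limit as $r\to0$ for all but countably many $\lambda\geq1$.

The characterisation theorem of regular variation \cite[Theorem~1.4.1]{BGT87} states that if such a limit exists for a set of $\lambda$ of positive measure, then it exists for all $\lambda>0$ and equals $\lambda^\nu$ for some $\nu\in\R$. Here $\nu\geq0$ by monotonicity, and $\chi(r)=cr^\nu$. The value $\nu=0$ would mean $q=\delta_0$.

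(ii) Put $\m_s(r)=s^\nu\m(r/s)/m_*$. The assumption and the boundedness of $\m$ give
\[
 |\m_s(r)-r^\nu|\leq Cs^{-\delta}r^{\nu+\delta}\qquad\text{for all }r>0.
\]
Let $g$ be $1$-Lipschitz with $|g(0)|\leq1$. An integration by parts, together with \eqref{eq:apriori}, shows for $s\geq2$ and $0<r\leq\infty$ that
\begin{equation}\label{eq:parts}
 \Bigl|\int_{[0,r]}g\,\ee^{-\widetilde W_s}\dd\m_s-\int_0^rg(x)\,\ee^{-\widetilde W_s(x)}\nu x^{\nu-1}\dd x\Bigr|\leq Cs^{-\delta}\min\{1,r^\nu\}.
\end{equation}
For $g=1$ the second integral is comparable to $\min\{1,r^\nu\}$. Thus the second condition in \eqref{eq:eps} holds with $\eps(s)=Cs^{-\delta}$ on some interval $[s_1,\infty)$ with $s_1\geq2$.

We also obtain $P_s(r)\asymp\min\{1,((1+s)r)^\nu\}$ for $s\geq s_1$. For $s\leq s_1$ the same relation follows directly from \eqref{eq:W} and $\m(r)\asymp\min\{1,r^\nu\}$. Hence, for $s\geq s_1$,
\[
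 G_s(r)\asymp\int_0^sA\bigl((1+s')r\bigr)\dd s'\asymp G_\nu^s(r).
\]
Proposition~\ref{Prop:inequality} now gives $\Delta(s)\leq Cs^{-\delta}$. Since $G_\nu\leq1$, this implies $|\widetilde W_s(r)-V_\nu(r)|\leq Cs^{-\delta}r$.

We combine this with \eqref{eq:apriori} and with \eqref{eq:parts} for $r=\infty$. It follows that the integrals of radial $1$-Lipschitz functions against $q_s$ and $F_\nu$ differ by $O(s^{-\delta})$. As both measures are isotropic, this bounds their Kantorovich distance. In particular, $s\cE(s)=\kappa_\nu+O(s^{-\delta})$. Integration of \eqref{eq:time} gives, for some $C_*>0$,
\[
 n=C_*s^{-\kappa_\nu}\bigl(1+O(s^{-\delta})\bigr),\qquad
 t=\frac{s^{1+\kappa_\nu}}{C_*(1+\kappa_\nu)}\bigl(1+O(s^{-\delta})\bigr).
\]
Eliminating $s$ concludes the proof.
\end{proof}

\section{An example: the exponent for regular data}\label{Sec:example}

Every centred Gaussian with positive definite covariance satisfies \eqref{eq:A2} and thus decays with the exponent $\xi_d$. Although this number is defined through a nonlinear problem, it can be located rather precisely.

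\begin{proposition}\label{Prop:bounds}
Let $\eta_d=2\sqrt{d+1}\,\Gamma(\frac{d+1}2)/(d\,\Gamma(\frac d2))$. Then
\[
 \frac{d\,\eta_d}{(d+1)\eta_d-1}\leq\xi_d\leq\frac{d\sqrt2}{(d+1)\sqrt2-1}.
\]
In particular, $d(1-\xi_d)\to1-2^{-1/2}$ as $d\to\infty$.
\end{proposition}

\begin{proof}
We first show that $F_d$ is a mixture of centred isotropic Gaussians. Suppose that the density $F$ proportional to $\exp(-\int_0^{|v|}G)$ is such a mixture, with random variance $S$. By \eqref{eq:sub},
\[
 \cK[F](r)=\E\int(1+aS)^{-d/2}\Bigl(1-\exp\Bigl(-\frac{ar^2}{2(1+aS)}\Bigr)\Bigr)\Pi(\mathrm{d}a).
\]
Thus $\cK[F]$ is a Bernstein function of $r^2$, and so is $\int_0^r\cT G=\int_0^1\cK[F](zr)\dd z/z$. It follows that $\exp(-\int_0^r\cT G)$ is completely monotone in $r^2$. By Bernstein's theorem it is again a Gaussian mixture. We start from $G\equiv1$, for which $\ee^{-r}$ has this property, and pass to the limit by Lemma~\ref{Lem:fixed}.

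Let $X,X'$ be independent with density $F_d$, and put $\eta=\E|X-X'|/\E|X|$. From \eqref{eq:kappa} we obtain
\[
 \xi_d=\frac{d\,\eta}{(d+1)\eta-1}.
\]
This is decreasing in $\eta$, so it remains to prove $\sqrt2\leq\eta\leq\eta_d$. With a standard Gaussian vector $N$ and independent variances $S,S'$, we have
\[
 \E|X|=\E|N|\,\E\sqrt S,\qquad\E|X-X'|=\E|N|\,\E\sqrt{S+S'}.
\]
The lower bound follows from $\sqrt{S+S'}\geq(\sqrt S+\sqrt{S'})/\sqrt2$.

For the upper bound, integration by parts gives $\E[|X|G_d(|X|)]=d$ and $\E[|X|^2G_d(|X|)]=(d+1)\E|X|$. Under the law weighted by $|X|$, the non-decreasing functions $|X|$ and $G_d(|X|)$ have non-negative covariance. Hence $d\,\E|X|^2\leq(d+1)(\E|X|)^2$, and
\[
 \E\sqrt{S+S'}\leq\Bigl(\frac2d\,\E|X|^2\Bigr)^{1/2}\leq\frac{\sqrt{2(d+1)}}d\,\E|X|.
\]
Since $\E|N|=\sqrt2\,\Gamma(\frac{d+1}2)/\Gamma(\frac d2)$, this is $\eta\leq\eta_d$. Finally, $\eta_d\to\sqrt2$ as $d\to\infty$.
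\end{proof}

In the dimensions $d=1,2,3$ the proposition gives, respectively,
\[
 0.728<\xi_1<0.774,\qquad0.851<\xi_2<0.873,\qquad0.899<\xi_3<0.912.
\]
The first interval contains the numerical value $0.7695$ of \cite{KrS01}, and the limit $d\to\infty$ is the one predicted there.

\end{document}
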